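\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\m}{\mathbf m}
\newcommand{\s}{\mathbf s}
\newcommand{\bu}{\mathbf u}
\newcommand{\bff}{\mathbf f}
\newcommand{\one}{\mathbf 1}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\WF}{\operatorname{WF}_{\rm A}}
\newcommand{\sing}{\operatorname{sing\,supp}_{\rm A}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem*{corollary}{Corollary}

\begin{document}

\title[A Poisson relation for Kramers rates]{A Poisson relation for Kramers rates\\ and tunnelling eigenvalues}
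\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the slow relaxation rates of the Kramers--Smoluchowski equation to all exponential orders in the temperature $h$, in any dimension. The coefficients of their characteristic polynomial are exactly the Laplace transforms, at $1/h$, of distributions on the half-line. For an analytic Morse potential these distributions are real analytic outside a countable set, the actions of closed chains of instantons. The same holds for every low-lying cluster of eigenvalues of a multi-well Schr\"odinger operator. For smooth potentials with non-degenerate wells we show that each tunnelling splitting, including those of excited states, either vanishes identically or has a finite exponential rate outside a thin set of values of $h$.
\end{abstract}

\maketitle

\section{Introduction}

At low temperature a Brownian particle in a potential with several wells relaxes exponentially slowly. The relaxation rates are the small eigenvalues of a Witten Laplacian, and their leading behaviour is the Eyring--Kramers law, proved by Bovier--Gayrard--Klein \cite{BGK}. Complete expansions in powers of the temperature are due to Helffer--Klein--Nier \cite{HKN} and, without generic assumptions, to Michel \cite{Mi}. Michel--Zworski \cite{MZ} used them to reduce the Kramers--Smoluchowski equation to a finite system, uniformly in time.

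These expansions see only the first exponential order. In physics the eigenvalues are expected to be governed, to every exponential order, by multi-instantons \cite{ZJ}. This has been studied mathematically in dimension one, by complex WKB methods for ordinary differential equations \cite{Vo,DDP,Ge}. Our aim is to prove a precise form of this principle in all dimensions, with no assumption on the instantons. The main point is that the inverse Laplace transform in the inverse temperature turns the eigenvalue equation into a wave equation, whose rays are the instantons.

Let $\varphi:\R^d\to\R$ be a Morse function such that, outside a compact set,
\begin{equation}\label{eq:phi}
|\nabla\varphi|\ge 1/C,\qquad |\varphi''|\le C|\nabla\varphi|^2,\qquad \varphi(x)\ge |x|/C .
\end{equation}
The generator of the Kramers--Smoluchowski equation $\partial_tp=\nabla\cdot(\nabla p+2h^{-1}p\nabla\varphi)$ is conjugate to $-h^{-2}\Delta_\varphi$, where
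\[
\Delta_\varphi=-h^2\Delta+V-h\Delta\varphi,\qquad V=|\nabla\varphi|^2 .
\]

For any $V\ge0$, a \emph{trajectory} is a non-constant solution $x(\tau)$ of
\[
\ddot x=\tfrac12\nabla V(x),\qquad |\dot x|^2=V(x).
\]
Its \emph{action} $\int V(x(\tau))\,d\tau$ is its length in the Agmon metric $Vdx^2$. If $a,b$ are zeros of $V$, an \emph{instanton} from $a$ to $b$ is a trajectory tending to $a$ as $\tau\to-\infty$ and to $b$ as $\tau\to+\infty$. A \emph{chain} is a finite sequence of instantons, each starting where the previous one ends. We put
\[
\cS_{ab}=\{\text{total actions of chains from $a$ to $b$}\},
\]
with $0\in\cS_{aa}$. These sets are countable when $V$ is analytic (Lemma \ref{l:geo}). For $V=|\nabla\varphi|^2$, the gradient lines of $\pm\varphi$ joining critical points are instantons. When $d\ge2$ there can be others.

If $B$ is a distribution supported in $[0,\infty)$, we write
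\begin{equation}\label{eq:lap}
q(h)=\int_0^\infty e^{-s/h}B(s)\,ds
\end{equation}
to mean the following two statements. First, for every $T\ge 0$ and every $\chi\in C_c^\infty(\R)$ equal to $1$ near $[0,T]$,
\begin{equation}\label{eq:trunc}
q(h)=\langle B,\chi e^{-s/h}\rangle+O(e^{-T/h}),\qquad h\to0 .
\end{equation}
This determines $B$. Second, for each small $h$,
\begin{equation}\label{eq:conv}
q(h)=\lim_{j\to\infty}\langle B,\chi_je^{-s/h}\rangle,\qquad \chi_j(s)=\int_s^\infty\beta^{*j},
\end{equation}
where $\beta\in C_c^\infty((1,2))$ is fixed with $\int\beta=1$, and $\beta^{*j}$ is its $j$-th convolution power.

The result is simplest for a double well. Assume that $\varphi$ has exactly two local minima, with $\varphi(\m_1)\ge\varphi(\m_2)$. Assume that there is a critical point $\s$, alone on its level, such that $\{\varphi<\varphi(\s)\}$ has two components and $\{\varphi\le\varphi(\s)\}$ is connected. Put $S=\varphi(\s)-\varphi(\m_1)$, and let $\lambda(h)$ be the first non-zero eigenvalue of $\Delta_\varphi$.

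\begin{theorem}\label{t:1}
Suppose that $\varphi$ is a real analytic double well satisfying \eqref{eq:phi}. Then
\[
h^{-1}\lambda(h)=\int_0^\infty e^{-s/h}B(s)\,ds ,
\]
where $B$ vanishes for $s<2S$ and is real analytic near every point outside the countable set $\cS=\cS_{\m_1\m_1}+\cS_{\m_2\m_2}$.

Let $\lambda(h)\sim he^{-2S/h}\sum_{k\ge0}a_kh^k$ be the Eyring--Kramers series. Its Borel transform $b(t)=\sum_{k\ge1}a_kt^{k-1}/(k-1)!$ converges near $0$, and near $2S$ we have
\[
B=a_0\delta_{2S}+b(s-2S)\one_{s>2S}.
\]
If $S'\in\cS\cup\{\infty\}$ is the next analytic singularity of $B$, then $b$ continues analytically along $[0,S'-2S)$ and
\[
\lambda(h)=he^{-2S/h}\Big(a_0+\int_0^Te^{-t/h}b(t)\,dt+O(e^{-T/h})\Big),\qquad 0<T<S'-2S .
\]
\end{theorem}

Theorem \ref{t:1} rests on two general results, valid for any number of wells and for all low-lying eigenvalues of $-h^2\Delta+V+hW$. Theorem \ref{t:2} gives the Laplace representation for smooth potentials. Theorem \ref{t:3}, the main result, locates the singularities for analytic potentials. It is an analogue of the Poisson relation for the wave trace \cite{Ch,DG}. The whole spectrum is replaced by a single cluster, regarded as a function of $h$, and closed geodesics are replaced by closed chains of instantons.

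These theorems also give lower bounds on tunnelling. The exponential rate of the ground state splitting in a symmetric double well was found by Simon \cite{Si2} and Helffer--Sj\"ostrand \cite{HS1}. For excited states cancellations can occur, and lower bounds have needed additional hypotheses; see Fefferman--Shapiro--Weinstein \cite{FSW1} for a recent discussion. We show that a splitting which is not identically zero has a finite exponential rate outside a thin set of $h$. For a doublet in an analytic potential, twice this rate is a sum of actions of closed chains.

Several ideas come from earlier work. The Laplace transform in $1/h$ was introduced on a formal level by Balian--Bloch \cite{BB}. Holomorphy in the large parameter was used in \cite{FSW2} to get the lower bound $\exp(-h^{-1-\varepsilon})$, outside a set of density zero, for magnetic double wells (which we do not treat). There the domain is a sector of opening less than $\pi$, whereas we need all of $\Re(1/h)\gg\log|1/h|$. Our estimate in that region is modelled on the viscosity limits of \cite{DZ,DR}. Lemma \ref{l:well} is related to the analytic uniqueness theorem at a hyperbolic fixed point of Bony--Fujii\'e--Ramond--Zerzeri \cite{BFRZ}, and its proof uses non-characteristic deformation, as in Bony--Schapira \cite{BS}.

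Like the classical Poisson relation, ours is an inclusion, and it may be strict. We make no claim about continuing $B$ around its singularities, where complex trajectories are expected to enter; see \cite{LLT} for conjectures of this kind about heat kernels.

\section{Smooth potentials}

Let $V,W\in C^\infty(\R^d;\R)$. We assume that
\begin{equation}\label{eq:H}
\begin{gathered}
V\ge0,\qquad V(a)=0\ \Longrightarrow\ V''(a)>0,\\
V\ge1/C\ \text{ and }\ |W|\le CV\ \text{ outside a compact set.}
\end{gathered}
\end{equation}
The zeros of $V$ are called \emph{wells}. Let $\omega_j(a)^2$, with $\omega_j>0$, be the eigenvalues of $\frac12V''(a)$. Near each well we use orthonormal coordinates centred at $a$ which diagonalize this matrix. The numbers
\[
\mu_{a,\alpha}=W(a)+\sum_{j}(2\alpha_j+1)\omega_j(a),\qquad \alpha\in\N^d,\quad \N=\{0,1,\dots\},
\]
are called \emph{levels}.

Fix a level $\mu_0$, attained by exactly $n$ pairs $(a,\alpha)$. By the harmonic approximation \cite{Si1,HS1}, the spectrum of $h^{-1}(-h^2\Delta+V+hW)$ in a small fixed neighbourhood of $\mu_0$ consists of $n$ eigenvalues $\mu_1(h),\dots,\mu_n(h)$, which tend to $\mu_0$. For $\Delta_\varphi$ the wells are all the critical points of $\varphi$, and $\mu_{a,\alpha}=0$ exactly when $a$ is a minimum and $\alpha=0$. So $\mu_0=0$ gives the slow relaxation rates.

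\begin{theorem}\label{t:2}
Assume \eqref{eq:H}, and let $q(h)$ be a symmetric polynomial in $\mu_1(h),\dots,\mu_n(h)$. Then \eqref{eq:lap} holds with a unique distribution $B_q$ supported in $[0,\infty)$. Either $q(h)=0$ for all small $h$, or $B_q\ne0$ and
\begin{equation}\label{eq:rate}
h\log|q(h)|\longrightarrow-\min\supp B_q
\end{equation}
as $h\to0$ outside a set of finite logarithmic measure $\int dh/h$.
\end{theorem}

We first record what this says about splittings.

\begin{corollary}
Let $\delta_1(h)\ge\delta_2(h)\ge\cdots$ be the distances $|\mu_i(h)-\mu_j(h)|$, $i<j$. For each $k$, either $\delta_k(h)=0$ for all small $h$, or there is $S_k\in[0,\infty)$ such that $h\log\delta_k(h)\to-S_k$ outside a set of finite logarithmic measure.
\end{corollary}

\begin{proof}
The $k$-th elementary symmetric function $q_k$ of the $\delta_i^2$ is a symmetric polynomial in the $\mu_j$, and $\delta_1^2\cdots\delta_k^2\le q_k\le C\delta_1^2\cdots\delta_k^2$. If $q_k\equiv0$ then $\delta_k\equiv0$. Otherwise apply \eqref{eq:rate} to $q_k$ and $q_{k-1}$. This also gives $2(S_1+\dots+S_k)=\min\supp B_{q_k}$.
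\end{proof}

\subsection{Laplace transforms}
Put $z=1/h$ and
\[
\Omega_K=\{z\in\C:\ \Re z>K\log(2+|\Im z|)\}.
\]
Let $\cA$ be the algebra of functions holomorphic and polynomially bounded near $\overline\Omega_K$ for some $K>0$. For $F\in\cA$, with $\Gamma=\partial\Omega_K$ oriented upwards, define
\begin{equation}\label{eq:BF}
\langle B_F,\chi\rangle=\frac1{2\pi i}\int_\Gamma F(\zeta)\Big(\int e^{s\zeta}\chi(s)\,ds\Big)d\zeta,\qquad\chi\in C_c^\infty(\R).
\end{equation}
The inner integral decays rapidly on $\Gamma$, so $B_F$ is a distribution. We use the same definition for $L^2$-valued $F$.

\begin{lemma}\label{l:lap}
Let $F,G\in\cA$.
\begin{enumerate}
\item[(i)] $B_F$ is supported in $[0,\infty)$, and $F(1/h)=\int_0^\infty e^{-s/h}B_F(s)\,ds$.
\item[(ii)] If $b\in\mathcal E'(\R)$ and $F(z)-\langle b,e^{-sz}\rangle=O(z^Me^{-Tz})$ as $z\to+\infty$, then $B_F=b$ on $(-\infty,T)$. Moreover $B_{FG}=B_F*B_G$ and $B_{zF}=\partial_sB_F$.
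\item[(iii)] If $F\not\equiv0$, then $B_F\neq0$ and \eqref{eq:rate} holds for $F(1/h)$ and $B_F$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $\supp\chi\subset(-\infty,0)$, we close the contour to the right and get $0$. Now let $\chi=1$ near $[0,T]$, let $z$ be large and real, and put $\kappa(w)=-\int_0^\infty e^{sw}\chi'(s)\,ds$. Apply \eqref{eq:BF} to $\chi e^{-sz}$ and integrate by parts in $s$. The part of $\chi'$ in $s<0$ gives $F(z)$ by the residue theorem, so
\[
F(z)-\langle B_F,\chi e^{-sz}\rangle=\frac1{2\pi i}\int_\Gamma\frac{F(\zeta)\kappa(\zeta-z)}{z-\zeta}\,d\zeta .
\]
On $\Gamma$ we have $|\kappa(\zeta-z)|\le C_M(1+|\zeta|)^{-M}e^{-Tz}$ for all $M$, which gives \eqref{eq:trunc}. For $\chi_j$ we have $\kappa=\kappa_1^j$, where $\kappa_1(w)=\int e^{sw}\beta(s)\,ds$. Since $\sup_\Gamma|\kappa_1(\zeta-z)|\le\frac12$ for large $z$, we get \eqref{eq:conv}.

(ii) Suppose that $b_1\in\mathcal E'$ and $\langle b_1,e^{-sz}\rangle=O(z^Me^{-Tz})$. The function $e^{Tz}\langle b_1,e^{-sz}\rangle$ is of exponential type, and is polynomially bounded on the imaginary axis and on the positive axis. By the Phragm\'en--Lindel\"of principle it is polynomially bounded in $\Re z\ge0$. Hence $\supp b_1\subset[T,\infty)$ by the Paley--Wiener--Schwartz theorem. Taking $b_1=\chi B_F-b$ proves the first claim. The other two follow by taking $b=(\chi B_F)*(\chi B_G)$ and $b=\partial_s(\chi B_F)$.

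(iii) The map $w\mapsto w+2K\log w$ sends a half-plane $\Re w>R$ into $\Omega_K$. So $f(w)=w^{-M}F(w+2K\log w)$ is bounded there for some $M$. The theorem of Ahlfors--Heins \cite{AH} says that for a bounded holomorphic $f\not\equiv0$ in a right half-plane there is $S_0\in[0,\infty)$ with the following properties: $|f(w)|\le Ce^{-S_0\Re w}$, and $w^{-1}\log|f(w)|\to-S_0$ for real $w$ outside a set of finite logarithmic measure. By the first property and (ii), $B_F=0$ on $(-\infty,S_0)$. By the second and \eqref{eq:trunc}, $B_F$ vanishes on no larger open half-line.
\end{proof}

\subsection{The resolvent at complex temperature}
Let
\[
L=L(z)=-z^{-1}\Delta+zV+W,
\]
defined for large $\Re z$ by its sectorial form on $H=\{u\in H^1:V^{1/2}u\in L^2\}$.

By the stable manifold theorem, near each well $a$ there is a smooth function $\psi=\frac12\sum\omega_jx_j^2+O(|x|^3)$ with $|\nabla\psi|^2=V$; see \cite{HS1}. The graphs $\dot x=\pm\nabla\psi$ are the local unstable and stable manifolds of $a$, and $\psi$ is analytic if $V$ is. Put $N_a(\rho)=\{\psi<\rho\}$ and $N(\rho)=\bigcup_aN_a(\rho)$. We always take $\rho\le\rho_0$, with $\rho_0$ so small that these sets have disjoint closures, on which $\psi''>0$. There
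\begin{equation}\label{eq:conj}
e^{z\psi}Le^{-z\psi}=X-z^{-1}\Delta,\qquad X=2\nabla\psi\cdot\nabla+\Delta\psi+W .
\end{equation}
On Taylor series at $a$, ordered by degree, $X$ is triangular with diagonal entries $\mu_{a,\alpha}$.

\begin{proposition}\label{p:res}
Let $E\subset\C$ be a compact set containing no level, and let $\rho\le\rho_0$. There are $k,K,C$ such that $L-\mu:H\to H^*$ is invertible for $z\in\Omega_K$ and $\mu\in E$, and
\[
\big\|(L-\mu)^{-1}\big(e^{-z\psi}g\one_{N(\rho)}\big)\big\|_{L^2}\le C\|g\|_{H^k(N(\rho))}.
\]
\end{proposition}

\begin{proof}
For large $\Re z$, adding a large multiple of the indicator function of a large ball makes $L-\mu$ coercive. So $L-\mu$ is Fredholm of index zero. It is therefore enough to prove the estimate for every $u\in H$ with $(L-\mu)u=e^{-z\psi}g\one_{N(\rho)}$. Put $v=e^{z\psi}u$ on $N(\rho)$.

If $\theta$ is real, bounded and Lipschitz and $w=e^{z\theta}u$, then
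\[
z^{-1}\nabla u\cdot\nabla(e^{z\theta}\bar w)=z^{-1}|\nabla w|^2-z|\nabla\theta|^2|w|^2+\nabla\theta\cdot(\bar w\nabla w-w\nabla\bar w).
\]
The last term is imaginary and $\Re z^{-1}>0$. Hence
\begin{equation}\label{eq:agmon}
\Re\langle e^{z\theta}(L-\mu)u,w\rangle\ge\int\big((V-|\nabla\theta|^2)\Re z+W-\Re\mu\big)|w|^2dx .
\end{equation}

\emph{Step 1: choice of $k$.} If $k$ is large, then for any $\rho'\le\rho$ and $\mu\in E$ the equation $(X-\mu)v_0=0$ has no non-zero solution in $H^k(N(\rho'))$. Indeed, by triangularity a solution vanishes at the wells to an order $\ell$ which tends to infinity with $k$. Along the flow $x(\tau)$ of $-2\nabla\psi$ we then have $|v_0(x(0))|\le e^{C\tau}|v_0(x(\tau))|=O(e^{C\tau-\ell\tau/C})$, which tends to $0$.

Differentiating \eqref{eq:conj} shows that $U=(e^{-z\psi}\partial^\alpha v)_{|\alpha|\le k}$ satisfies
\[
(L-\mu+b)U=(e^{-z\psi}\partial^\alpha g)_{|\alpha|\le k},
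\]
where $b(x)$ is a smooth matrix independent of $z$. At a well, the block of $b$ with indices of length $k$ is $\operatorname{diag}(2\omega\cdot\alpha)$. So we can fix $k$ large, and then $\rho'<\rho/8$ small, such that on $N'=N(\rho')$
\begin{equation}\label{eq:pos}
\Re\langle(W-\mu+b)Y,Y\rangle\ge|Y|^2-C\sum_{|\alpha|<k}|Y_\alpha|^2
\end{equation}
for all vectors $Y$.

\emph{Step 2: decay away from the wells.} Let $\theta_1=\psi$ on $N'$, $\theta_1=(\psi+\rho')/2$ on $N(\rho)\setminus N'$, and $\theta_1=(\rho+\rho')/2$ elsewhere. Then $V-|\nabla\theta_1|^2$ vanishes on $N'$ and is at least $\frac34V$ outside. For large $\Re z$, \eqref{eq:agmon} gives
\begin{equation}\label{eq:dec}
\|u\|\le\|e^{z\theta_1}u\|\le C\big(\|v\|_{L^2(N')}+\|g\|_{L^2}\big).
\end{equation}
Let $\chi\in C_c^\infty(N(\rho))$ equal $1$ on $N(3\rho/4)$. On $\{\rho/2<\psi<\rho\}$ we have $\theta_1\ge\rho/4$. Interior elliptic estimates lose only powers of $|z|$, so
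\begin{equation}\label{eq:comm}
e^{\rho'\Re z}\|[L,\chi]U\|\le C|z|^Me^{-\rho\Re z/8}\big(\|v\|_{L^2(N')}+\|g\|_{H^k}\big).
\end{equation}
The factor $|z|^Me^{-\rho\Re z/8}$ is bounded on $\Omega_K$ if $K$ is large.

\emph{Step 3: the estimate near the wells.} Apply \eqref{eq:agmon} to $\chi U$, with $\theta=\psi$ on $N'$ and $\theta=\rho'$ elsewhere. On $N'$ use \eqref{eq:pos}. Outside $N'$ the term $V\Re z$ dominates. With \eqref{eq:comm} we get
\begin{equation}\label{eq:Hk}
\|v\|_{H^k(N')}\le C\big(\|v\|_{H^{k-1}(N')}+\|g\|_{H^k}\big).
\end{equation}
We claim that $\|v\|_{H^{k-1}(N')}\le C\|g\|_{H^k}$ if $K$ is large. Otherwise there are sequences with $|z_j|\to\infty$, $\mu_j\to\mu\in E$, $g_j\to0$ in $H^k$ and $\|v_j\|_{H^{k-1}(N')}=1$. By \eqref{eq:Hk} and Rellich's theorem, a subsequence converges in $H^{k-1}$ to a non-zero $v_0\in H^k(N')$. By \eqref{eq:conj}, $(X-\mu)v_0=0$, which contradicts Step 1. The claim and \eqref{eq:dec} give the proposition.
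\end{proof}

\subsection{Proof of Theorem \ref{t:2}}
Let $\gamma$ be a small circle around $\mu_0$. From now on $E$ is a closed annulus containing $\gamma$ in its interior and containing no level. By Proposition \ref{p:res}, the projector
\[
\Pi(z)=\frac1{2\pi i}\int_\gamma(\mu-L(z))^{-1}d\mu
\]
is holomorphic in the connected set $\Omega_K$. Its rank is $n$ for large real $z$, hence everywhere. The traces of $L^j\Pi$ are holomorphic. They are bounded, because the eigenvalues of $L$ on the range of $\Pi$ lie inside $\gamma$. Thus $q(1/z)\in\cA$, and Lemma \ref{l:lap} applies. \qed

\section{Analytic potentials}

Let $\cS$ be the set of finite sums of elements of the sets $\cS_{aa}$, where $a$ runs over the wells at which $\mu_0$ is a level. The chains themselves may pass through any wells.

\begin{theorem}\label{t:3}
Suppose that $V$ and $W$ are real analytic and satisfy \eqref{eq:H}. Then $\cS$ is countable, and for every $q$ as in Theorem \ref{t:2} the analytic singular support of $B_q$ satisfies
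\[
\sing B_q\subset\cS .
\]
\end{theorem}

A distribution cannot be analytic at the left end of its support. So $\min\supp B_q\in\cS$ in \eqref{eq:rate}, and the exponents in the Corollary satisfy $2(S_1+\dots+S_k)\in\cS$.

We use the calculus of the analytic wave front set $\WF$ from \cite[\S\S8.4--8.6]{Ho}, and two classical theorems about a differential operator $P$ with analytic coefficients and principal symbol $p$.
\begin{itemize}
\item \emph{Propagation} \cite{Ho71}. The set $\WF(u)\setminus\WF(Pu)$ lies in $p^{-1}(0)$. If $p$ is real then, in the region where $d_\xi p\ne0$, it is a union of maximal bicharacteristics of the complement of $\WF(Pu)$.
\item \emph{Zerner's theorem} \cite{Ze}. A holomorphic solution of $Pu=g$ on one side of a smooth real hypersurface extends across a point of that hypersurface if $g$ and the coefficients are holomorphic near the point and $p$ does not vanish on the complex conormal there.
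\end{itemize}

\subsection{Instantons}

\begin{lemma}\label{l:geo}
\begin{enumerate}
\item[(i)] The function $\psi$ is convex along any arc of a trajectory in $\overline{N(\rho)}$, and the arc has action at most $C_0\rho$.
\item[(ii)] A maximal half-trajectory of finite action tends to a well. Near that well $\dot x=\nabla\psi$ for a backward half, and $\dot x=-\nabla\psi$ for a forward half.
\item[(iii)] The sets $\cS_{ab}$ are countable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Along the arc, $\ddot\psi=\psi''(\dot x,\dot x)+\psi''(\nabla\psi,\nabla\psi)\ge V/C$ and $|\dot\psi|\le V\le C\rho$. Integrate the first inequality.

(ii) Since $V\ge1/C$ near infinity, the half-trajectory is bounded, so it exists for infinite time. The function $V(x(\tau))$ is integrable and Lipschitz, so it tends to $0$. Hence the trajectory lies on the unstable or stable manifold of a well.

(iii) Fix $T\in\N$. Start trajectories at $x(0)\in\partial N_a(\rho_0)$ with $\dot x=\nabla\psi$. The conditions $x(T)\in N_b(\rho_0)$ and $\dot x(T)=-\nabla\psi(x(T))$ define an analytic subset of an open part of $\partial N_a(\rho_0)$. It is a countable union of connected analytic manifolds. The corresponding instantons have action
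\[
\psi(x(0))+\tfrac12\int_0^T(|\dot x|^2+V)\,d\tau+\psi(x(T)).
\]
By the first variation formula, this has zero derivative along each manifold. Every instanton from $a$ to $b$ occurs for some $T$.
\end{proof}

In particular every instanton has action at least $\rho_0$.

\subsection{The transport operator}
Under the correspondence $z\leftrightarrow\partial_s$, the operator $z(L-\mu)$ becomes
\[
\Box=V\partial_s^2+(W-\mu)\partial_s-\Delta .
\]
This is a wave operator for the Agmon metric, and it degenerates at the wells. Near a well, the change of variable $t=s-\psi(x)$ turns it into
\[
Q=\partial_t(X-\mu)-\Delta .
\]
The next lemma is a form of the analytic WKB construction of \cite{HS1}. We need its dependence on the radius. The well is at $x=0$, and $\mathbb D(r)\subset\C^d$ is the polydisc of radius $r$.

\begin{lemma}\label{l:CK}
There are $r_0,c_0>0$ such that the following holds, uniformly for $\mu\in E$, when $r\le r_0$. The operator $X-\mu$ has an inverse $R$ on holomorphic functions in $\mathbb D(r)$. If $v_0$ is holomorphic in $\mathbb D(r)$ and $g$ is holomorphic in $\{|t-t_*|<r^2\}\times\mathbb D(r)$, then
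\[
Qv=g,\qquad v|_{t=t_*}=v_0
\]
has a unique holomorphic solution near $(t_*,0)$, and this solution is holomorphic in $\{|t-t_*|<c_0r^2\}\times\mathbb D(r/2)$.
\end{lemma}

\begin{proof}
Let $\|\sum f_\alpha x^\alpha\|_r=\sum|f_\alpha|r^{|\alpha|}$. Write $X=X_0+X_1$, where $X_0x^\alpha=\mu_{a,\alpha}x^\alpha$ and $X_1=O(|x|^2)\cdot\nabla+O(|x|)$. Since $|\mu_{a,\alpha}-\mu|\ge(1+|\alpha|)/C$, the operator $R_0=(X_0-\mu)^{-1}$ satisfies
\[
\|R_0f\|_r+r\|\nabla R_0f\|_r\le C\|f\|_r .
\]
So $X_1R_0$ has norm $O(r)$, and $R=R_0(1+X_1R_0)^{-1}$ satisfies the same estimate for small $r$. Also $X-\mu$ is injective on formal series. Cauchy's inequality gives $\|\Delta Rf\|_{r'}\le Cr^{-1}(r-r')^{-1}\|f\|_r$ for $r'<r$. Using $j$ equal steps,
\[
\|(\Delta R)^jf\|_{r/2}\le(Cj/r^2)^j\|f\|_{3r/4}.
\]
For $w=(X-\mu)v$ the equation reads $\partial_tw=\Delta Rw+g$. Hence at $t=t_*$
\[
\partial_t^jw=(\Delta R)^jw+\sum_{i<j}(\Delta R)^i\partial_t^{j-1-i}g .
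\]
The norm $\|\cdot\|_{r/2}$ of this is $O(j!\,(C/r^2)^j)$, with $C$ independent of $r$ and of the data. Summing the Taylor series in $t$ proves the lemma.
\end{proof}

The proof also applies when $W$ is matrix valued and diagonal at the well.

\subsection{Singularities at a well}
Covectors are denoted by $\sigma\,dt+\xi\cdot dx$. The next lemma says that a well cannot emit singularities without receiving any.

\begin{lemma}\label{l:well}
Let $\mu\in E$. Suppose that near $(t_0,0)$ the distribution $v$ satisfies $Qv=0$ and $\WF(v)\subset\{\xi=0\}$. Then $v$ is analytic near $(t_0,0)$.
\end{lemma}

\begin{proof}
Take $t_0=0$, and write $t=t'+it''$, $x=x'+ix''$. Fix small $r,\kappa>0$, such that the hypotheses hold near the closed real ball of radius $r$.

\emph{Step 1: extension to a wedge.} By \cite[Corollary 8.4.13]{Ho}, near this ball $v=v_++v_-$ with $\WF(v_\pm)\subset\{\xi=0,\ \pm\sigma>0\}$. So $g=Qv_+=-Qv_-$ is analytic. We treat $v_+$; the argument for $v_-$ is symmetric. By \cite[Theorem 8.4.15]{Ho}, $v_+$ is the boundary value of a holomorphic function in
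\[
\varepsilon|x''|<t''<\delta,\qquad\varepsilon=\kappa r/4,
\]
for some $\delta>0$. We take $\delta$ so small that $g$ and the coefficients of $Q$ are holomorphic for $|t''|,\varepsilon|x''|\le\delta$. The extension solves $Qv_+=g$.

\emph{Step 2: non-characteristic surfaces.} Choose $\eta\in(0,1)$ so small that $\nu=\kappa\eta$ satisfies $3\nu r^2<\delta$ and $2d\nu<c_0$. Choose a smooth function $m$ on $[0,\infty)$ with
\[
m(y)=\nu y\ \text{ near }0,\qquad \nu\le m'\le\kappa/\eta,\qquad m(\eta^2r^2)\ge\nu r^2/2 .
\]
Define
\[
\Phi=\nu(t'^2+|x'|^2)+m(|x''|^2)\quad\text{on}\quad\cK=\{(t',x):\ t'^2+|x'|^2\le r^2,\ |x''|\le\eta r\}.
\]
Then
\begin{equation}\label{eq:K}
\Phi\le2\nu r^2\ \text{ and }\ \varepsilon|x''|\le\nu r^2/4\ \text{ on }\cK,\qquad\Phi\ge\nu r^2/2\ \text{ on }\partial\cK .
\end{equation}

We claim that the surfaces $t''=y+\Phi$ are non-characteristic where $x\ne0$. The complex conormal is
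\[
\sigma=1-2i\nu t',\qquad\xi=-2(m'x''+i\nu x').
\]
Put $J=\nu|x'|^2+m'|x''|^2$. Then $J\ge\nu|x|^2$ and $\nu m'\le\kappa^2$. Since $\psi$ is real for real $x$,
\[
\Re\partial_j\psi=\omega_jx_j'+O(|x|^2),\qquad\Im\partial_j\psi=\omega_jx_j''+O(|x||x''|).
\]
For small $r$ it follows that
\begin{gather*}
\Im(\nabla\psi\cdot\xi)=-2(m'x''\cdot\Im\nabla\psi+\nu x'\cdot\Re\nabla\psi)\le-J\min_j\omega_j,\\
\nu|\Re(\nabla\psi\cdot\xi)|\le C\nu m'|x''||x|\le C\kappa J,\qquad|\Im(\xi\cdot\xi)|=8\nu m'|x'\cdot x''|\le8\kappa J,
\end{gather*}
with constants independent of $\kappa$ and $\eta$. Thus for small $\kappa$ the symbol $2\sigma\nabla\psi\cdot\xi-\xi\cdot\xi$ has negative imaginary part when $x\ne0$. This proves the claim.

\emph{Step 3: deformation.} For $y>0$ let
\[
Z_y=\{(t',x)\in\operatorname{int}\cK,\ \ \min(\varepsilon|x''|,\,y+\Phi)<t''<\delta\}.
\]
By \eqref{eq:K}, $Z_{\nu r^2}$ lies in the wedge. Let $y_*$ be the infimum of the $y>0$ such that $v_+$ extends to $Z_y$, and suppose that $y_*>0$. Then $v_+$ extends to $Z_{y_*}$. The set $\{y_*+\Phi\le\varepsilon|x''|\}$ is compact in $\operatorname{int}\cK$ by \eqref{eq:K}, and $x''\ne0$ on it. Over this set, Zerner's theorem extends $v_+$ across $t''=y_*+\Phi$. The local extensions agree, by analytic continuation in $t$. By compactness $v_+$ extends to $Z_y$ for some $y<y_*$, a contradiction.

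Hence $y_*=0$. Near the origin, $v_+$ is therefore holomorphic in the convex set $t''>\nu(t'^2+|x|^2)$. Apply Lemma \ref{l:CK} with a small radius $r_1$, with $t_*=2id\nu r_1^2$, and with $v_0=v_+(t_*,\cdot)$. Since $|t_*|<c_0r_1^2$, it extends $v_+$ to a neighbourhood of $(0,0)$.
\end{proof}

\subsection{Propagation along chains}
Fix wells $a,b$, polynomials $g,\tilde g$, and $\rho<\rho_0$. Put
\[
f=e^{-z\psi}g\one_{N_a(\rho)},\qquad\tilde f=e^{-z\psi}\tilde g\one_{N_b(\rho)},\qquad F_\mu(z)=\int\big((L-\mu)^{-1}f\big)\tilde f\,dx .
\]
By Proposition \ref{p:res}, $F_\mu\in\cA$, uniformly for $\mu\in E$.

\begin{proposition}\label{p:prop}
The analytic singular supports of $B_{F_\mu}$, $\mu\in E$, and of $\int_\gamma\mu^jB_{F_\mu}\,d\mu$, $j\in\N$, are contained in $\cS_{ab}+2\rho\N$.
\end{proposition}

\begin{proof}
Let $\bu(s,x)$ be the distribution associated with $(L-\mu)^{-1}f$ by \eqref{eq:BF}. It vanishes for $s<0$, and
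\[
\Box\bu=\partial_s\bff,\qquad\bff=\delta(s-\psi)\,g\one_{N_a(\rho)} .
\]
The characteristic set of $\Box$ is $|\xi|^2=V\sigma^2$. Call a curve $(s(\tau),x(\tau))$ a \emph{ray} if $x$ is a trajectory and $\dot s=V(x)$; we refer to $s$ as time. Away from the wells, the bicharacteristics are the rays lifted by $\xi=-\sigma\dot x$, with $\sigma\ne0$ constant.

The set $\WF(\bff)$ is contained in the union of the conormal bundles of $\{s=\psi\le\rho\}$ and of its edge $\{s=\psi=\rho\}$. So its characteristic points with $x\ne a$ are of two kinds. Either $s=\psi$ and $\dot x=\nabla\psi$, and the ray left $a$ at time $0$. Or $s=\psi=\rho$ and $\dot x=-\nabla\psi$, and the ray goes on to reach $a$ at time $2\rho$. We call the part of the latter ray with $s\ge\rho$ an \emph{edge segment}.

For a well $c$, let $\Sigma_c$ be the set of $s$ with $(s,c)\in\sing\bu$. If $c=a$ we add the point $0$.

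\emph{Step 1. A characteristic point of $\WF(\bu)$ away from the wells lies on an edge segment, or on a ray which left some well $c$ at a time in $\Sigma_c$.}

Follow its bicharacteristic backwards. If it meets $\WF(\bff)$, we are done. If not, it stays in $\WF(\bu)$, hence in $s\ge0$. So it has finite action, and it tends to a well by Lemma \ref{l:geo}. The limit point is singular, since $\sing\bu$ is closed.

\emph{Step 2. If $s_0\in\Sigma_c$ and $(s_0,c)\ne(0,a)$, then some ray which reaches $c$ at time $s_0$ carries a point of $\WF(\bu)$.}

Choose $\rho'$ so small that $\bff=0$ near $\{|s-s_0|\le2C_0\rho'\}\times\overline{N_c(\rho')}$. In the variables $(s,x)$, the condition $\xi=0$ of Lemma \ref{l:well} reads $\xi=-\sigma\nabla\psi$. So there are points $p_j\in\WF(\bu)$ with $|\sigma|=1$ and $\xi\ne-\sigma\nabla\psi$, whose base points tend to $(s_0,c)$. They are characteristic. Hence they are not over $c$, and they lie on rays with $\dot x\ne\nabla\psi$.

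By Lemma \ref{l:geo} these rays, followed backwards, reach $\partial N_c(\rho')$. They do so at points of $\WF(\bu)$, and a subsequence of these points converges to some $p\in\WF(\bu)$. Since $c$ is an equilibrium, the parameter interval from $\partial N_c(\rho')$ to $p_j$ has length tending to infinity. So the forward ray from $p$ stays in $\overline{N_c(\rho')}$ and tends to $c$.

For any $\epsilon>0$ this ray is in $N_c(\epsilon)$ at some parameter value. For large $j$ the ray through $p_j$ is then also in $N_c(\epsilon)$, and by convexity it stays there until $p_j$. By Lemma \ref{l:geo}(i), the arrival time differs from $s_0$ by at most $2C_0\epsilon$. So it equals $s_0$.

\emph{Step 3: induction.} Combine Steps 1 and 2. If $s_0\in\Sigma_c$, then either $c=a$ and $s_0\in\{0,2\rho\}$, or $s_0$ is the sum of an element of some $\Sigma_{c'}$ and the action of an instanton from $c'$ to $c$. These actions are at least $\rho_0$, and $\Sigma_{c'}\subset[0,\infty)$. After finitely many steps we get
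\[
\Sigma_c\subset\cS_{ac}+\{0,2\rho\}.
\]
By Step 1, a ray which carries a point of $\WF(\bu)$ and reaches $c$ does so at a time in the same set.

\emph{Step 4: the pairing.} By \eqref{eq:BF},
\[
B_{F_\mu}(s)=\int_{N_b(\rho)}\bu(s-\psi(x),x)\,\tilde g(x)\,dx .
\]
By the rules for products and integrals \cite[\S8.5]{Ho}, this is analytic near $s_0$ unless $\WF(\bu)$ contains a point $(s_0-\psi(x),x;\sigma,\xi)$ such that
\[
x\in N_b(\rho),\ \ \xi=\sigma\nabla\psi,\qquad\text{or}\qquad x\in\partial N_b(\rho),\ \ \xi\in\R\nabla\psi .
\]
(Regularization in $s$ shows that the product with $\one_{N_b(\rho)}$ given by these rules is the $L^2$ product used above.)

In the first case, either $x=b$ and $s_0\in\Sigma_b$, or the point is on a ray reaching $b$ at time $s_0$. In the second case the point is characteristic, unless $b=a$ and $s_0=2\rho$. Its ray then reaches $b$ at time $s_0$, or left $b$ at time $s_0-2\rho$; in the last event $s_0-2\rho\in\Sigma_b$ by Step 1. In every case $s_0\in\cS_{ab}+2\rho\N$.

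\emph{Step 5: integration in $\mu$.} Let $s_0\notin\cS_{ab}+2\rho\N$, and let $\chi\in C_c^\infty$ equal $1$ near $s_0$. Put
\[
I(\mu,s',\sigma)=\langle B_{F_\mu},\chi(s)e^{-i\sigma s-|\sigma|(s-s')^2/2}\rangle,\qquad s',\sigma\in\R .
\]
This is holomorphic in $\mu$ and bounded by $C(1+|\sigma|)^M$ on $E$. Analyticity of $B_{F_\mu}$ at $s_0$ is equivalent to the existence of an integer $\ell\ge1$ such that $|I|\le\ell e^{-|\sigma|/\ell}$ for $|s'-s_0|\le1/\ell$ and all $\sigma$; see \cite{Sj}. By Baire's theorem, one $\ell$ works for all $\mu$ in some disc in $E$. The two-constants theorem then gives such a bound uniformly on $\gamma$. So the contour integrals are analytic at $s_0$.
\end{proof}

\subsection{Analytic symbols}
Here $z$ is real and large. Let $\cG$ be the set of functions of the form
\[
c+\int_0^\delta e^{-tz}b(t)\,dt+O(e^{-\delta z}),
\]
for some $\delta>0$ and some $b$ analytic near $[0,\delta]$. One may always decrease $\delta$. These are the classical analytic symbols of \cite{Sj}, and they form an algebra. We call an element \emph{elliptic} if $c\ne0$. Solving a Volterra equation shows that elliptic elements are invertible in $\cG$. Integration by parts shows that an element which is not exponentially small is $z^{-j}$ times an elliptic one.

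An \emph{amplitude} is a function $A=A^0(x)+\int_0^\delta e^{-tz}A^1(t,x)\,dt$ with $A^0$ and $A^1$ analytic. Suppose that $\phi$ is analytic near $0\in\R^k$, with a non-degenerate minimum $\phi(0)=0$, and that $\chi$ is a cutoff with small support, equal to $1$ near $0$. Then
\begin{equation}\label{eq:laplace}
z^{k/2}\int\chi e^{-z\phi}A\,dx\in\cG,\quad\text{and it is elliptic if }A^0(0)\ne0 .
\end{equation}
Indeed, for $k\ge1$ the analytic Morse lemma writes the integral, up to an exponentially small error, as a truncated Laplace transform of $s^{k/2-1}$ times a convergent series. Multiplication by $z^{k/2}$ replaces $s^{k/2+j-1}/\Gamma(k/2+j)$ by $s^{j-1}/\Gamma(j)$, which is read as $\delta_0$ for $j=0$.

\begin{lemma}\label{l:wkb}
For $f$ as in Proposition \ref{p:prop} there are an amplitude $A$, a cutoff $\chi$ equal to $1$ near $a$, and $\delta'>0$ such that
\[
\Pi f=\chi e^{-z\psi}A+O_{H^1}(e^{-\delta'z}),\qquad A^0=-\frac1{2\pi i}\int_\gamma Rg\,d\mu .
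\]
\end{lemma}

\begin{proof}
Use Lemma \ref{l:CK} to solve $Qv=0$ with $v|_{t=0}=R\Delta Rg$. For small $\delta$ put $A_\mu=Rg+\int_0^\delta e^{-tz}v\,dt$. Integration by parts gives
\[
(X-\mu-z^{-1}\Delta)A_\mu=g-z^{-1}e^{-\delta z}(X-\mu)v|_{t=\delta}.
\]
By \eqref{eq:conj}, $(L-\mu)(\chi e^{-z\psi}A_\mu)-f$ is exponentially small in $L^2$. Since $L$ is self-adjoint, $(L-\mu)^{-1}:L^2\to H^1$ is polynomially bounded for $\mu\in\gamma$. Apply it and integrate over $\gamma$.
\end{proof}

\subsection{Proof of Theorem \ref{t:3}}
The set $\cS$ is countable by Lemma \ref{l:geo}. Fix $s_0\notin\cS$. By countability we can choose $\rho<\rho_0$ such that $s_0\notin\cS+2\rho\N$.

For a set $\Sigma\ni0$ closed under addition, put
\[
\cA(\Sigma)=\{F\in\cA:\ \sing B_F\subset\Sigma\}.
\]
This is an algebra, because $\sing(B_F*B_G)\subset\sing B_F+\sing B_G$. It contains all real powers of $z$.

Let $(a_j,\alpha_j)$, $1\le j\le n$, be the pairs with level $\mu_0$. Put
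\[
f_j=x^{\alpha_j}e^{-z\psi}\one_{N_{a_j}(\rho)},\qquad G_{jk}=\int(\Pi f_j)f_k\,dx,\qquad M_{jk}=\int(L\Pi f_j)f_k\,dx .
\]
For real $z$, rescale $x$ by $z^{1/2}$. Then $f_j/\|f_j\|$ converges to a non-zero multiple of the Hermite function of index $\alpha_j$, plus Hermite functions of strictly lower level. Cut-off Hermite functions are quasi-modes of $L$ with error $o(1)$. So the vectors $\Pi f_j/\|f_j\|$ are asymptotically orthogonal, with norms bounded below. They form a basis of the range of $\Pi$, and $\det G$ is bounded below by a power of $1/z$. Therefore
\begin{equation}\label{eq:det}
\det(yG-M)=\det G\,\prod_{j=1}^n(y-\mu_j).
\end{equation}

By Proposition \ref{p:prop}, the singularities associated with $G_{jk}$ and $M_{jk}$ lie in $\cS_{a_ja_k}+2\rho\N$. Expand the determinant and decompose each permutation into cycles. This shows that all coefficients of the polynomial \eqref{eq:det} belong to $\cA(\cS+2\rho\N)$.

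It remains to divide by $\det G$. By Lemma \ref{l:wkb} and \eqref{eq:laplace}, $z^{d/2}G_{jk}\in\cG$. So $D=z^\ell\det G$ is an elliptic element of $\cG$ for some $\ell$. For every small $\delta$ we can write
\[
1/D=D_\delta+O(e^{-\delta z}),\qquad D_\delta=c+\int_0^\delta e^{-tz}b(t)\,dt ,
\]
with $b$ analytic. Choose $\delta$ such that $s_0\notin\Sigma:=\cS+2\rho\N+\delta\N$. Then $D_\delta$ and $Y=1-DD_\delta$ belong to $\cA(\Sigma)$. By Lemma \ref{l:lap}(ii), $\supp B_Y\subset[\delta,\infty)$.

Let $p\in\cA$ be a coefficient of $\prod(y-\mu_j)$. By \eqref{eq:det}, $p(1-Y)=pDD_\delta\in\cA(\Sigma)$. For every $k$,
\[
p=p(1-Y)(1+Y+\dots+Y^{k-1})+pY^k,
\]
and $B_{pY^k}$ vanishes on $(-\infty,k\delta)$. Hence $p\in\cA(\Sigma)$. These coefficients generate the symmetric polynomials, so $B_q$ is analytic near $s_0$. \qed

\section{The double well}

We now prove Theorem \ref{t:1}. Apply Theorems \ref{t:2} and \ref{t:3} to $\Delta_\varphi$, with $\mu_0=0$ and $q=\mu_1+\mu_2=\lambda/h$. This gives the Laplace representation and $\sing B\subset\cS$. We shall show that
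\begin{equation}\label{eq:goal}
e^{2Sz}z\lambda(1/z)\ \text{ is an elliptic element of }\cG .
\end{equation}
By Lemma \ref{l:lap}(ii) and Watson's lemma, \eqref{eq:goal} gives the stated form of $B$ on $(-\infty,2S+\delta)$ for some $\delta>0$. Then $B(2S+t)$ is the continuation of $b$, and the last formula of the theorem follows from \eqref{eq:trunc}.

To prove \eqref{eq:goal} we use the supersymmetric method of \cite{HS4,HKN}, as presented in \cite{MZ}, together with Lemma \ref{l:wkb}. Let $z$ be real, normalize $\varphi(\m_1)=0$, and put $d_z=\nabla+z\nabla\varphi$. Then $L=z^{-1}d_z^*d_z$. On one-forms the corresponding operator is $L+2\varphi''$. Let $\Pi^{(1)}$ be its spectral projector near $0$. By \cite{HS4,HKN}, its rank is the number of critical points of index one, the rest of the spectrum stays away from $0$, and $d_z\Pi=\Pi^{(1)}d_z$.

\subsection{A quasi-mode for the gap}
Let $E_1$ be the component of $\{\varphi<S\}$ containing $\m_1$. For small $\epsilon>0$ let $\chi_\epsilon\in C_c^\infty(E_1)$ equal $1$ on $E_1\cap\{\varphi\le S-\epsilon\}$. Put $f=(\chi_\epsilon-c(z))e^{-z\varphi}$, with $c(z)$ chosen so that $f\perp e^{-z\varphi}$. Then
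\[
\|f\|^2=\int\chi_\epsilon^2e^{-2z\varphi}-\Big(\int\chi_\epsilon e^{-2z\varphi}\Big)^2\Big/\int e^{-2z\varphi}.
\]
By \eqref{eq:laplace}, $z^{d/2}\|f\|^2$ is elliptic, whether or not $\varphi(\m_2)=0$. Also $\|d_zf\|=O(e^{-(S-\epsilon)z})$, so $f-\Pi f$ and $\lambda$ are exponentially small. Since $\Pi f$ is an eigenfunction of $L$ with eigenvalue $z\lambda$,
\begin{equation}\label{eq:ray}
z\lambda=\frac{\|\Pi^{(1)}d_zf\|^2}{z\|\Pi f\|^2},\qquad z^{d/2}\|\Pi f\|^2\ \text{ is elliptic.}
\end{equation}

\subsection{The flux through the saddle}
Let $a$ be a critical point of index one, and let $e_a$ be a unit eigenvector for the negative eigenvalue of $\varphi''(a)$. The proof of Lemma \ref{l:wkb} applies to $L+2\varphi''$ and gives
\[
w_a:=\Pi^{(1)}\big(e^{-z\psi}e_a\one_{N_a(\rho)}\big)=\chi_ae^{-z\psi}A_a+O_{H^1}(e^{-\delta z}),\qquad A_a^0(a)=e_a .
\]
The $w_a$ form a basis of the range of $\Pi^{(1)}$, orthogonal up to exponentially small errors, and each $z^{d/2}\|w_a\|^2$ is elliptic. Since $d_z^*w_a$ is in the range of $\Pi$, we have $\|d_z^*w_a\|\le z\lambda^{1/2}\|w_a\|=O(e^{-\delta z})$, after decreasing $\delta$. The number $\delta$ does not depend on $\epsilon$, and we take $\epsilon<\delta/2$.

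By the Morse lemma, $\s$ has index one, and the closures of the two components of $\{\varphi<S\}$ meet only at $\s$. Near $\s$ they lie on opposite sides of the hyperplane through $\s$ orthogonal to $e_{\s}$. So there is a bounded smooth open set $\Theta$ whose boundary coincides with this hyperplane near $\s$, and such that
\[
\Theta\cap\{\varphi<S\}=E_1,\qquad\partial\Theta\cap\{\varphi\le S\}=\{\s\}.
\]
On the support of $\one_\Theta-\chi_\epsilon$ we have $\varphi\ge S-\epsilon$. Also $e^{-z\varphi}d_z^*w_a=-\operatorname{div}(e^{-z\varphi}w_a)$. With $\mathbf n$ the outer normal, it follows that
\[
\langle w_a,d_zf\rangle=\langle d_z^*w_a,\chi_\epsilon e^{-z\varphi}\rangle=-\int_{\partial\Theta}\chi_ae^{-z(\psi+\varphi)}A_a\cdot\mathbf n+O(e^{-(S+\delta/2)z}).
\]
For $a\ne\s$ we have $\psi+\varphi>S$ on $\partial\Theta\cap\supp\chi_a$, so $e^{Sz}\langle w_a,d_zf\rangle$ is exponentially small. For $a=\s$, the function $\psi+\varphi$ has a non-degenerate minimum $S$ on the hyperplane. By \eqref{eq:laplace}, $z^{(d-1)/2}e^{Sz}\langle w_{\s},d_zf\rangle$ is elliptic.

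Hence $z^{d/2-1}e^{2Sz}\|\Pi^{(1)}d_zf\|^2$ is elliptic. Together with \eqref{eq:ray} this gives \eqref{eq:goal}, and Theorem \ref{t:1} is proved. \qed

\end{document}
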